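# The blocks of random planar maps with large faces and the backbone exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the size of the 2-connected blocks of Boltzmann planar maps in the dense phase $\alpha\in(1,3/2)$, where the boundary of a large face is a stable looptree of index $\beta=(\alpha-1/2)^{-1}$. The largest block of a map with $n$ edges has $n^{\chi+o(1)}$ edges, where $\chi=2(\beta+1-\theta)/(\beta+2)$ and $\theta$ is the non-trivial root of
$$\sin(2\pi\theta/\beta)=\theta\,\sin(2\pi/\beta).$$
Nolin, Qian, Sun and Zhuang obtained this equation for the backbone exponent of planar percolation, using SLE and Liouville conformal field theory. Here it comes from deleting one edge of a block. As an application, the largest block of a critical percolation cluster with $n$ edges in a random quadrangulation has $n^{0.7720\ldots+o(1)}$ edges, and this exponent is transcendental.

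## 1. Introduction

### 1.1. Large blocks of Boltzmann maps

This paper is about what remains of a random planar map with large faces once it has been cut at all its cut vertices. All maps are planar, rooted and bipartite. A *block* is a map with at least one edge and no cut vertex; a single edge is a block. The blocks of a map $\mathbf m$ are its maximal submaps with this property. They partition its edges, and we write $\mathsf L(\mathbf m)$ for the number of edges of the largest one.

Given nonnegative numbers $\mathsf q=(q_k)_{k\ge1}$, give a map the weight $\prod_f q_{\deg(f)/2}$, the product being over its faces. We suppose that $\mathsf q$ is admissible, meaning that the equation $x=1+\sum_k\binom{2k-1}{k-1}q_kx^k$ has a positive solution, and we call $Z$ the smallest one. The weights can then be normalized into the Boltzmann distribution $\mathbb P_{\mathsf q}$. The formulas
$$\mu(0)=1/Z,\qquad \mu(k)=\binom{2k-1}{k-1}Z^{k-1}q_k\quad(k\ge1)$$
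define a probability measure. Throughout, $\mathsf q$ is *non-generic critical in the dense phase*:
$$\mu\text{ has mean }1,\text{ and }\mu([k,\infty))\text{ is regularly varying with index }-\alpha,\text{ where }1<\alpha<3/2. \tag{1}$$
We set $\beta=(\alpha-1/2)^{-1}\in(1,2)$. Let $\mathfrak M_n$ be a Boltzmann map conditioned to have $n$ edges, for those $n$ for which this is possible. Let $\mathcal M_k$ be a Boltzmann map with perimeter $2k$: its root face has degree $2k$ and carries no weight.

Richier [Ric18] proved that under (1) the boundary of $\mathcal M_k$, rescaled by $k^{1/\beta+o(1)}$, converges to the $\beta$-stable looptree of [CK14]. Kortchemski and Richier [KR20] found a circle in the dilute and generic phases, when the perimeter is conditioned to be at least $2k$, and the Brownian tree in the subcritical phase. Curien, Miermont and Riera [CMR25] then obtained the scaling limit of the whole map, whose faces are self-intersecting exactly when $\alpha<3/2$.

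The cut vertices of a map are the points where a face touches itself. These results therefore tell how a dense map can be disconnected along one face, but not how much of it survives when it is cut along all faces at once. A uniform map has a block of linear size [GW99, BFSS01, AB19]. That result rests on a substitution between generating functions in one variable. With face weights, the substitution acts on the whole sequence $\mathsf q$. To our knowledge, the order of magnitude of the blocks was not known for any sequence satisfying (1).

Set $\omega=\pi/\beta$. We shall see that the entire function
$$\Theta(s)=\frac{\sin(2\omega s)-s\sin(2\omega)}{s(s^2-1)} \tag{2}$$
has exactly one zero $\theta$ in $(0,\beta)$, and that $\theta>\beta/2$. Define
$$\delta_-=\beta+1-\theta,\qquad \delta_+=\beta+1+\theta,\qquad \chi=\frac{\delta_-}{\alpha\beta}=\frac{2(\beta+1-\theta)}{\beta+2}.$$

**Theorem 1.** *Under (1), the convergences*
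$$\frac{\log\mathsf L(\mathfrak M_n)}{\log n}\xrightarrow[n\to\infty]{}\chi,\qquad\qquad \frac{\log\mathsf L(\mathcal M_k)}{\log k}\xrightarrow[k\to\infty]{}\frac{\delta_-}{\beta}$$
*hold in probability. Moreover, for every $\varepsilon>0$ there are $C,c>0$ such that $n^{\chi-\varepsilon}\le\mathsf L(\mathfrak M_n)\le n^{\chi+\varepsilon}$ with probability at least $1-Ce^{-n^c}$.*

Since $\beta/2<\theta<\beta$, we have $1<\delta_-<\alpha\beta$. Thus a dense map has no giant block, yet its blocks are polynomially larger than the loops of its boundary. The second exponent $\delta_+$ appears when the map is not conditioned.

**Theorem 2.** *Under (1), as $n\to\infty$,*
$$\mathbb P_{\mathsf q}\big(\text{the block of the root edge has at least }n\text{ edges}\big)=n^{-\delta_+/\delta_-+o(1)}.$$

### 1.2. A peeling estimate

Deleting the root edge of a block with perimeter $\ell$ leaves a chain of blocks, with perimeters $\ell_1,\ell_2,\ldots$ This decomposition goes back to Brown [Bro63]. Under the law $\mathbf P_\ell$ of a Boltzmann block with perimeter $\ell$, defined in Section 2, it is the first step of a branching process. Equation (2) comes from the following result.

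**Theorem 3.** *There is a positive function $a$, regularly varying with index $\beta-2$, with the following property. For every $p\in(1,2\beta+1)$, writing $s=p-\beta-1$,*
$$\frac1{a(\ell)}\Big(\mathbf E_\ell\Big[\sum_h(\ell_h/\ell)^p\Big]-1\Big)\xrightarrow[\ell\to\infty]{}\frac{\Gamma(s+1)}{\Gamma(s+\beta-1)}\cdot\frac{\sin(2\omega s)-s\sin(2\omega)}{\sin(\omega s)\,\sin(\omega(s-1))}.$$
*The singularities of the limit are removable. It is positive for $1<p<\delta_-$ and negative for $\delta_-<p<\delta_+$.*

The idea of reading a volume exponent from the zeros of such a function is taken from [BBCK18], where it is applied to the usual peeling of a map. That exploration splits the map into at most two parts at each step. Ours produces a whole chain, as in the simple peeling of [BC22]. The chain is a two-dimensional renewal process, whose steps are the two sides of a loop on the spine of the boundary looptree.

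### 1.3. Applications to percolation

The backbone exponent $\xi$ of critical planar percolation governs the probability that two disjoint open paths join a point to a distant boundary. Nolin, Qian, Sun and Zhuang [NQSZ23] proved that $\xi=0.356666\ldots$ is transcendental and solves
$$\frac{\sqrt{36\xi+3}}{4}+\sin\Big(\frac{2\pi\sqrt{12\xi+1}}{3}\Big)=0 .$$
This is the equation $\Theta(\theta)=0$ for $\beta=3/2$ and $\theta=\frac12\sqrt{12\xi+1}=1.1489\ldots$

Curien and Richier [CR20] proved that for critical bond percolation on a critical Boltzmann quadrangulation, the open cluster of the origin is a Boltzmann map satisfying (1) with $\alpha=7/6$. Theorem 1 therefore gives the following.

**Corollary 4.** *Condition this cluster to have $n$ edges. Then, in probability, its largest block has $n^{\chi+o(1)}$ edges, where*
$$\chi=\frac{10-2\sqrt{12\xi+1}}{7}=0.7720\ldots$$
*is transcendental.*

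**Remark (KPZ relation).** The work [NQSZ23] also computes an exponent $\xi(\kappa)$ of $\mathrm{SLE}_\kappa$ for every $\kappa\in(4,8)$. With $\kappa=4\beta$, it is given by $\theta^2=2\beta\xi+(\beta-1)^2$. The KPZ relation [DS11] with $\gamma^2=4/\beta$ reads $\xi/2=\Delta^2/\beta+(1-1/\beta)\Delta$. It predicts that a backbone with perimeter $\ell$ has size $\ell^{2(1-\Delta)}=\ell^{\delta_-}$. Proposition 9 below confirms this prediction throughout the dense phase. Our proofs use neither SLE nor the KPZ relation, and they give no information on Euclidean lattices.

Section 2 describes the decompositions of maps that we need, and Section 3 estimates the weights involved. Theorem 3 is proved in Section 4. In Section 5 we deduce the size of a Boltzmann block, and Section 6 contains the proofs of Theorems 1 and 2.

We write $\mathrm{RV}(\varrho)$ for "regularly varying with index $\varrho$". The uniform convergence theorem, Potter's bounds and Karamata's theorems [BGT89] are used freely. The positive constants $C,c$ may change from line to line.

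## 2. Maps and blocks

### 2.1. Boltzmann distributions

We recall two classical facts.

The first comes from the bijections of [BDG04, JS15]; see also [MM07]. Let $\mathcal T$ be a Bienaymé–Galton–Watson (BGW) tree with offspring law $\mu$. The maps with $n$ edges and a distinguished vertex have total weight $2Z\,\mathbb P(|\mathcal T|=n+1)$. In this correspondence, the half-degrees of the faces are the non-zero offspring numbers. By Kemperman's formula and the local limit theorem [IL71, Theorem 4.2.1],
$$\mathbb P_{\mathsf q}(n\text{ edges})\ge n^{-2-1/\alpha-o(1)} \tag{3}$$
along the multiples of the greatest common divisor of the support of $\mu$.

For the second fact, let $G$ be the generating function of $\mu$, and set $\gamma(t)=1-G'(1-t)$. This function is increasing, bounded by $1$, and $\mathrm{RV}(\alpha-1)$ at $0$. Let $F_k(u)$ be the total weight of maps with perimeter $2k$, with an extra factor $u\in[0,1]$ per vertex. Then (see [BBG12] or [Cur23, Chapter 3])
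$$F_k(u)=\binom{2k}k\int_0^uR(v)^k\,\mathrm dv,\qquad\text{where } R(u)=Z(1-\eta)\ \text{ if }\ 1-u=Z\int_0^\eta\gamma(t)\,\mathrm dt. \tag{4}$$
Set $F_k=F_k(1)$, $F(x)=\sum_{k\ge0}F_kx^k$ and $r=1/(4Z)$. Then
$$F_k=\binom{2k}kZ^{k+1}\int_0^1(1-t)^k\gamma(t)\,\mathrm dt,$$
so $F_kr^k$ is $\mathrm{RV}(-1-1/\beta)$. Differentiating (4) at $u=1$ gives
$$\mathbb E|V(\mathcal M_k)|=\binom{2k}k\frac{Z^k}{F_k}=k^{\alpha+o(1)},\qquad \sum_{k\ge1}q_kF_k\,\mathbb E|V(\mathcal M_k)|<\infty. \tag{5}$$

The number of edges of $\mathcal M_k$ also has finite mean. Indeed, collapsing the inner faces of degree $2$ leaves at most $2|V|$ edges. Each of them was repeated an independent geometric number of times, with ratio $q_1<1$.

### 2.2. Blocks and the boundary looptree

A map with at least one edge is obtained in a unique way from its root block by inserting a map, possibly reduced to a vertex, in every corner [Tut63]. The root face of an inserted map merges with the face that contains the corner.

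Call a map a *filled block* if nothing is inserted in the corners of the root face. Let $B_\ell$ be the total weight of filled blocks with perimeter $\ell$, the root face carrying no weight. Let $\mathbf P_\ell$ be the corresponding probability measure, for even $\ell\ge2$. Under $\mathbf P_\ell$, we denote by $N$ the number of edges of the root block, and by $V$ the number of vertices of the whole filled block. By Section 2.1, $\mathbf E_\ell[N]<\infty$.

Summing over the inserted maps gives
$$F(z^2)=1+\sum_{\ell\ge2}B_\ell\,\big(zF(z^2)\big)^\ell. \tag{6}$$
It also shows that a face of degree $d$ of the root block has effective weight
$$\hat q_d=\sum_kq_k\,[z^{2k}]\big(zF(z^2)\big)^d.$$
We normalize these weights by setting
$$y=\sqrt r\,F(r),\qquad b_\ell=B_\ell\,y^\ell,\qquad w_d=\hat q_d\,y^{2-d}.$$
They are positive for even indices $\ge2$ and vanish for odd indices. For real $x\ge1$, we write $b(x)$ and $w(x)$ for their values at the smallest even integer $\geq x$.

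By (6), $\nu(0)=1/F(r)$ and $\nu(\ell)=b_\ell/F(r)$ define a probability measure. Iterating the decomposition along the root face recovers the description of [Ric18], which is the starting point of [KR20]. The boundary of $\mathcal M_k$ is the looptree of a $\mathrm{BGW}_\nu$ tree conditioned to have $2k+1$ vertices. Given the tree, the vertices with $\ell\geq2$ children carry independent filled blocks with law $\mathbf P_\ell$.

The size $\tau_1$ of the unconditioned tree satisfies $\mathbb P(\tau_1=2k+1)=F_kr^k/F(r)$. It is almost surely finite and has infinite mean, so $\nu$ is critical. Equivalently,
$$\sum_{i,j\ge1}b_{i+j}=\sum_{\ell\ge2}(\ell-1)b_\ell=1. \tag{7}$$

### 2.3. Peeling a block

Consider a block with perimeter $\ell$ that is not a single edge. Let $d$ be the degree of the inner face incident to its root edge. Deleting this edge leaves a chain of blocks joining its endpoints, which we call *pieces*.

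The $h$-th piece has $i_h\ge1$ edges along the root face and $j_h\ge1$ edges along the inner face. Its perimeter is $\ell_h=i_h+j_h$, and
$$\sum_hi_h=\ell-1,\qquad\sum_hj_h=d-1.$$
Conversely, closing any such chain with an edge gives a block. Hence, under $\mathbf P_\ell$, a given outcome has probability
$$\frac{w_d}{b_\ell}\prod_hb_{i_h+j_h}, \tag{8}$$
and given the outcome the filled pieces are independent with laws $\mathbf P_{\ell_h}$. A single edge is deleted without leaving any piece. Iterating produces a multitype branching process, indexed by perimeters, whose total progeny is $N$.

Set $\Pi(u,v)=\sum_{i,j\ge1}b_{i+j}u^iv^j$. For $m,m'\ge0$ and $j\ge1$, define
$$U(m,m')=[u^mv^{m'}]\,\frac1{(1-\Pi(u,v))^2},\qquad A(m,j)=\sum_{m'\ge0}U(m,m')\,w_{m'+j+1}.$$
Note that $A(m,j)=0$ unless $m+j$ is odd. Summing (8) over the two chains that lie before and after a marked piece gives, for $f\ge0$,
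$$\mathbf E_\ell\Big[\sum_hf(i_h,j_h)\Big]=\sum_{m=0}^{\ell-2}\sum_{j\ge1}A(m,j)\,\frac{b_{i+j}}{b_\ell}\,f(i,j),\qquad i=\ell-1-m. \tag{9}$$

## 3. The weights of blocks

### 3.1. Local estimates

The regular variation of the tail of $\nu$ is proved in [Ric18]. We need a local statement.

**Proposition 5.** *Along even integers, $b_\ell$ and $w_\ell$ are $\mathrm{RV}(-\beta-1)$, and $|b_{\ell+2}-b_\ell|\le Cb_\ell/\ell$.*

*Proof.* **Step 1: the resolvent on its cut.** Let $W(x)=\sum_kF_kx^{-2k-1}$ and $\mathcal W(x)=W(2\sqrt Zx)/y$. By (4),
$$\mathcal W(x)=\mathbb E[x^{-\tau_1}]=\frac{\sqrt Z}{2y}\int_0^1\frac{\gamma(t)\,\mathrm dt}{\sqrt{x^2-1+t}} .$$
The integral is analytic and non-zero outside $[-1,1]$. It extends continuously to the closed upper half-plane. Its boundary value $\mathcal W_+$ has negative imaginary part on $(-1,1)$, and $\mathcal W_+(1)=1$.

Tutte's equation $F_k=\sum_mq_mF_{k+m-1}+\sum_{i+j=k-1}F_iF_j$, valid for $k\ge1$, can be written
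$$W^2-(x-Q)W+P=0,\qquad Q(x)=\sum_mq_mx^{2m-1},\qquad P(x)=1-\sum_{0\le j<m}q_mF_j\,x^{2(m-1-j)}.$$
All these series converge absolutely on $|x|=2\sqrt Z$. Indeed, $q_mr^{-m}\sim2Z\sqrt{\pi m}\,\mu(m)$ is summable.

The left-hand side is analytic in the upper half-disc, continuous on its closure and zero on its arc. It therefore vanishes identically. On the real segment, the boundary value of $W$ is thus a non-real root of a real quadratic, and its squared modulus is $P(x)$. Since $P$ is strictly decreasing on $[0,2\sqrt Z]$,
$$|\mathcal W_+(x)|>1\qquad\text{for }0\le x<1. \tag{10}$$

Next, $\int_0^\infty t^{\alpha-1}\big(t^{-1/2}-(t+\zeta)^{-1/2}\big)\mathrm dt$ is a positive multiple of $\zeta^{1/\beta}$, up to and including $\arg\zeta=\pi$. Dominated convergence therefore gives
$$\mathcal W_+(1-t)=1-\big(e^{i\omega}+o(1)\big)\Lambda(t)\qquad(t\downarrow0), \tag{11}$$
where $\Lambda$ is positive and $\mathrm{RV}(1/\beta)$ at $0$.

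**Step 2: the sequence $b_\ell$.** Let $\varphi$ be the generating function of $\nu$. Near infinity, $\mathcal W$ is the inverse of $v\mapsto\varphi(v)/v$. Apply Lagrange inversion, then collapse the contour onto $[-1,1]$. For even $\ell\ge2$ this gives
$$(\ell-1)\nu(\ell)=-\frac1{2\pi i}\oint\mathcal W(x)^{1-\ell}\,\mathrm dx=\frac2\pi\int_0^1\operatorname{Im}\big[\mathcal W_+(x)^{1-\ell}\big]\,\mathrm dx .$$

Choose $t_\ell$ with $\ell\Lambda(t_\ell)\to1$, so that $t_\ell$ is $\mathrm{RV}(-\beta)$. By (10), the part of the integral away from $1$ is exponentially small. Near $1$, substitute $x=1-t_\ell t$. Since $\cos\omega<0$, (11) bounds the integrand by $Ce^{-c\sqrt t}$. Hence
$$\frac{(\ell-1)\nu(\ell)}{t_\ell}\longrightarrow\frac2\pi\operatorname{Im}\int_0^\infty\exp\big(e^{i\omega}t^{1/\beta}\big)\,\mathrm dt=\frac2\pi\,\Gamma(\beta+1)\sin(\pi(\beta-1))>0 .$$

Taking the difference between the indices $\ell+2$ and $\ell$ multiplies $\mathcal W_+^{1-\ell}$ by $\mathcal W_+^{-2}-1$, which is $O((1+t)/\ell)$. So $(\ell+1)\nu(\ell+2)-(\ell-1)\nu(\ell)=O(t_\ell/\ell)$. Both claims on $b_\ell$ follow.

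**Step 3: the sequence $w_d$.** Let $\tau_d$ be the sum of $d$ independent copies of $\tau_1$, and set $\Upsilon=\sum_kq_kr^{-k}\delta_{2k}$. Then
$$w_d=y^2\int\mathbb P(\tau_d=n)\,\Upsilon(\mathrm dn),$$
and the tail $\overline\Upsilon$ of $\Upsilon$ is $\mathrm{RV}(-1/\beta)$.

Choose $n_d$ with $d\,\mathbb P(\tau_1>n_d)\to1$, so that $n_d$ is $\mathrm{RV}(\beta)$. By the local limit theorem, $n_d\mathbb P(\tau_d=n)-2g(n/n_d)\to0$ uniformly over even $n$, where $g$ is a stable density on $\mathbb R_+$. For $n\le n_d$, splitting $\tau_d$ into two halves gives
$$n_d\,\mathbb P(\tau_d=n)\le C\,\mathbb P(\tau_1\le n)^{d/2}\le C\exp\big(-c\sqrt{n_d/n}\big).$$
Therefore $n_dw_d/\overline\Upsilon(n_d)$ converges to a positive multiple of $\int_0^\infty g(t)t^{-1-1/\beta}\,\mathrm dt$, which is finite and positive. Thus $w_d$ is $\mathrm{RV}(-\beta-1)$. ∎

### 3.2. A long boundary encloses many vertices

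**Lemma 6.** *For every $\varepsilon>0$ there are $C,c>0$ such that $\mathbf P_\ell(V\le n)\le Ce^{-n^c}$ whenever $\ell\ge n^{1/(\alpha\beta)+\varepsilon}$.*

*Proof.* Since $V\ge\ell$, we may assume that $\ell\le n$. Take $\eta=n^{-1/\alpha}$ and $u$ as in (4), so that $1-u=n^{-1+o(1)}$.

The weight $u^{V-1}$ is multiplicative when maps are glued at a vertex. Hence (6) remains true when $F_k$ is replaced by $F_k(u)/u$ and $B_\ell$ by $B_\ell\mathbf E_\ell[u^{V-1}]$. Evaluating it at $z=1/(2\sqrt{R(u)})$ and using (4) gives
$$B_\ell\,\mathbf E_\ell[u^{V-1}]\;y_u^\ell\le C,\qquad\text{where } y_u=\frac{\sqrt Z}{2u}\int_0^{1-\eta}\frac{\gamma(\eta+t)}{\sqrt t}\,\mathrm dt .$$
The same formula with $\eta=0$ and $u=1$ gives $y$. Since $\gamma$ is increasing and $1/\beta<1$,
$$y_u-y\ \ge\ c\sqrt\eta\,\big(\gamma(\eta)-\gamma(\eta/2)\big)-C\eta\ =\ \eta^{1/\beta+o(1)} .$$
By Markov's inequality,
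$$\mathbf P_\ell(V\le n)\le Cu^{-n}b_\ell^{-1}(y/y_u)^\ell\le\exp\big(n^{o(1)}-n^{\varepsilon-o(1)}\big).\qquad∎$$

## 4. The peeling estimate

### 4.1. Towards the proof of Theorem 3

Set $\psi(\lambda)=e^\lambda\varphi(e^{-\lambda})-1$, and define
$$\rho(x)=\frac{x\,\psi(1/x)}{\nu(0)},\qquad a(x)=\frac{x\,w(x)}{\rho(x)^2}\qquad(x\ge1).$$
Since $\nu$ is critical, Proposition 5 shows that $\rho(x)\asymp x^2b(x)$ and that $\rho$ is $\mathrm{RV}(1-\beta)$. Hence $a$ is $\mathrm{RV}(\beta-2)$. The function of Theorem 3 will be a constant multiple of $a$.

**Lemma 7.** *The following assertions hold.*

(i) *There is a measure $\mathcal U$ on $\mathbb R_+^2$ with Laplace transform $\big(\frac{\lambda-\zeta}{\lambda^\beta-\zeta^\beta}\big)^2$. Set*
$$\mathcal A(\mathrm dm,\mathrm dj)=\tfrac12\int_{m'}\mathcal U(\mathrm dm,\mathrm dm')\,(m'+j)^{-\beta-1}\,\mathrm dj .$$
*Then, as $x\to\infty$, we have the weak convergence of finite measures*
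$$\frac1{a(x)}\sum_{m,j}A(m,j)\Big(1\wedge\frac{m+j}x\Big)\delta_{(m/x,\,j/x)}\longrightarrow\big(1\wedge(m+j)\big)\,\mathcal A(\mathrm dm,\mathrm dj).$$

(ii) *We have $\sum_{m\le x}A(m,j)\le Cw(j)\rho(x)^{-2}$ for all $x,j\ge1$.*

(iii) *We have $\sum_{m,j}A(m,j)=1$.*

We postpone the proof to Section 4.3 and first derive Theorem 3. Say that a piece is *giant* if $i_h\ge\ell/2$. There is at most one giant piece.

**Lemma 8.** *We have $\mathbf E_\ell\big[\sum_{h\text{ not giant}}\ell_h\big]\le C\ell\,a(\ell)$ for every even $\ell\geq4$.*

*Proof.* Since $\sum_hi_h=\ell-1$, formula (9) and Lemma 7(iii) give
$$\frac1{\ell-1}\mathbf E_\ell\Big[\sum_{h\text{ not giant}}i_h\Big]=\sum_{m,j}A(m,j)\Big(1-\mathbf 1_{m<\ell/2}\,\frac{i\,b_{i+j}}{(\ell-1)b_\ell}\Big),\qquad i=\ell-1-m .$$
By Proposition 5, the factor in parentheses is $O(1\wedge\frac{m+j}\ell)$ when $m+j$ is odd. By Lemma 7(i), the sum is $O(a(\ell))$.

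It remains to compare $j_h$ with $i_h$. Fix $m$, and hence $i$. If $j'\le i<j$ all have the same parity, then $A(m,j)\le CA(m,j')$, because $w$ is regularly varying with negative index. Also,
$$\sum_{j>i}j\,b_{i+j}\le Ci^2b(i)\le C\sum_{j'\le i}i\,b_{i+j'}.$$
It follows that $\sum_jA(m,j)\,j\,b_{i+j}\le C\sum_jA(m,j)\,i\,b_{i+j}$. We conclude by summing over $m\geq\ell/2$ in (9). ∎

Now fix $p\in(1,2\beta+1)$ and $s=p-\beta-1\in(-\beta,\beta)$. Write $\ell'=\ell-1-m+j$. By (9) and Lemma 7(iii),
$$\mathbf E_\ell\Big[\sum_h(\ell_h/\ell)^p\Big]-1=\sum_{m,j}A(m,j)\Big(\mathbf 1_{m\le\ell-2}\,\frac{\ell'^{\,p}\,b_{\ell'}}{\ell^p\,b_\ell}-1\Big).$$
Let $\varepsilon<1/2$. We separate three kinds of pieces.

- **Small pieces, $\ell'\le\varepsilon\ell$.** These are not giant. By Lemma 8, they contribute at most $C\varepsilon^{p-1}a(\ell)$.
- **Large pieces, $\ell'\ge\ell/\varepsilon$.** Here $\ell'\asymp j$. By Lemma 7(ii), they contribute at most
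$$C\rho(\ell)^{-2}\sum_{j\ge\ell/(2\varepsilon)}w(j)\,\frac{j^pb(j)}{\ell^pb_\ell}\le C\varepsilon^ca(\ell),$$
because $p-2\beta-2<-1$.
- **Remaining pieces.** Restrict the indicator to $\varepsilon\ell<\ell'<\ell/\varepsilon$. By Proposition 5, the factor in parentheses is then $O_\varepsilon(1\wedge\frac{m+j}\ell)$. After rescaling, it converges locally uniformly away from the lines $m=1$ and $1-m+j\in\{\varepsilon,1/\varepsilon\}$.

The measure $\mathcal A$ is homogeneous of degree $\beta-2$ and absolutely continuous in $j$, so it does not charge these lines. We apply Lemma 7(i) and then let $\varepsilon\to0$. This gives
$$\frac1{a(\ell)}\Big(\mathbf E_\ell\Big[\sum_h(\ell_h/\ell)^p\Big]-1\Big)\longrightarrow\Phi(s):=\int\mathcal A(\mathrm dm,\mathrm dj)\big(\mathbf 1_{m<1}(1-m+j)^s-1\big), \tag{12}$$
where the integral converges absolutely. In particular, $\Phi$ is analytic and strictly convex on $(-\beta,\beta)$.

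### 4.2. Computation of the limit

*Proof of Theorem 3.* By analyticity, it suffices to compute $\Phi(s)$ for $1-\beta<s<0$. By homogeneity,
$$x^{s+\beta-2}\,\Phi(s)=\int\mathcal A(\mathrm dm,\mathrm dj)\big(\mathbf 1_{m<x}(x-m+j)^s-x^s\big).$$
Integrate against $e^{-x}\mathrm dx$. Fubini's theorem applies, because the integral of the absolute value scales in the same way. We get
$$\Gamma(s+\beta-1)\Phi(s)=\int\mathcal A(\mathrm dm,\mathrm dj)\Big(e^{-m}\int_0^\infty e^{-i}(i+j)^s\,\mathrm di-\Gamma(s+1)\Big).$$
Now use the two identities
$$(m'+j)^{-\beta-1}=\frac1{\Gamma(\beta+1)}\int_0^\infty\zeta^\beta e^{-\zeta(m'+j)}\,\mathrm d\zeta,\qquad\iint e^{-i-\zeta j}(i+j)^s\,\mathrm di\,\mathrm dj=\Gamma(s+1)\,\frac{\zeta^{-s-1}-1}{1-\zeta},$$
together with the Laplace transform of $\mathcal U$ at $(1,\zeta)$ and at $(0,\zeta)$. They yield
$$\Phi(s)=\frac{\Gamma(s+1)\,I(s)}{2\,\Gamma(\beta+1)\,\Gamma(s+\beta-1)},\qquad I(s)=\int_0^\infty\Big(\frac{\zeta^\beta(1-\zeta)(\zeta^{-s-1}-1)}{(1-\zeta^\beta)^2}-\zeta^{1-\beta}\Big)\mathrm d\zeta .$$
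With $\zeta=e^t$, this becomes
$$I(s)=\int_{\mathbb R}\Big(\frac{e^{-st}-e^t-e^{(1-s)t}+e^{2t}}{4\sinh^2(\beta t/2)}-e^{(2-\beta)t}\Big)\mathrm dt .$$

Expand $1/(4\sinh^2(\beta t/2))=\sum_{k\ge1}ke^{-k\beta|t|}$ and integrate term by term. For $|z|<\beta$,
$$\int_{\mathbb R}\frac{e^{zt}-1-zt}{4\sinh^2(\beta t/2)}\,\mathrm dt=\frac1\beta\sum_{k\ge1}\frac{2z^2}{k^2\beta^2-z^2}=\frac{1-\omega z\cot(\omega z)}\beta .$$
The same formula holds for $\beta<z<2\beta$ if $e^{(z-\beta)t}$ is subtracted from the integrand. Only the term $k=1$ is affected, and it takes the same form.

We apply this with $z=-s,\,1,\,1-s,\,2$. The constant and linear terms cancel. Using $2\cot2\omega-\cot\omega=-\tan\omega$, we obtain
$$I(s)=-\frac\omega\beta\Big(s\cot(\omega s)-(s-1)\cot(\omega(s-1))-\tan\omega\Big)=-\frac{\omega}{2\beta\cos\omega}\cdot\frac{\sin(2\omega s)-s\sin(2\omega)}{\sin(\omega s)\sin(\omega(s-1))}.$$
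Since $\cos\omega<0$, this is the announced limit, up to a positive constant that we absorb into $a$.

It remains to study the sign. We have
$$\Phi(s)=C\,\Theta(s)\cdot\Gamma(s+2)\cdot\frac s{\sin(\omega s)}\cdot\frac{s-1}{\Gamma(s+\beta-1)\sin(\omega(s-1))}.$$
The last three factors extend to positive continuous functions on $(-\beta,\beta)$. For the last one, note that $\Gamma(s+\beta-1)$ and $\sin(\omega(s-1))$ both change sign at $s=1-\beta$. So $\Phi$ and $\Theta$ have the same sign.

The function $\Theta$ is even. Since $\sin2\omega<0$, it is negative on $[0,\beta/2]$ and positive at $\beta$. As $\Phi$ is strictly convex, $\Theta$ has exactly two zeros $\pm\theta$ in $(-\beta,\beta)$, and $\theta>\beta/2$. Moreover, $\Phi$ is negative on $(-\theta,\theta)$ and positive on $(-\beta,-\theta)$. ∎

### 4.3. Proof of Lemma 7

**Estimates on $U$.** Summing the geometric series in $\Pi$ gives
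$$1-\Pi(e^{-\lambda},e^{-\zeta})=\frac{\psi(\lambda)-\psi(\zeta)}{\nu(0)(e^\lambda-e^\zeta)} .$$
Hence, for distinct $\lambda,\zeta\ge0$,
$$\rho(x)^2\sum_{m,m'}U(m,m')e^{-(\lambda m+\zeta m')/x}\longrightarrow\Big(\frac{\lambda-\zeta}{\lambda^\beta-\zeta^\beta}\Big)^2 .$$
By the continuity theorem for Laplace transforms, $\rho(x)^2U$, rescaled by $x$, converges vaguely to a measure $\mathcal U$ with this transform. We also have
$$\sum_{m\geq0}\sum_{m'\le x}U(m,m')\le\frac C{\rho(x)^2},\qquad\qquad\sum_{m\geq0}\sum_{m'\le x}m\,U(m,m')\le\frac{Cx}{\rho(x)^2}. \tag{13}$$
The first bound follows from the case $\lambda=0$. For the second, write
$$\sum_{m,m'} mU(m,m')v^{m'}=\frac2{(1-\Pi(1,v))^{3}}\sum_{i,j}i\,b_{i+j}v^j,$$
take $v=e^{-1/x}$, and use $\sum_ii\,b_{i+j}\le C\rho(j)$.

Since $U$ is symmetric and $w_{m'+j+1}\le Cw(j)$, the first bound in (13) proves (ii).

**Proof of (i).** For $D$ a power of $2$, let $A_D$ be the part of the sum defining $A$ in which $D\le m'+j+1<2D$. Let $g$ be either the constant function $1$ or $\rho$, so that $\sum_{j\le2D}g(j)\le CDg(D)$. By (13),
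$$\sum_{m,j}A_D(m,j)\,g(j)\Big(1\wedge\frac{m+j}x\Big)\le C\,a(D)\,g(D)\Big(1\wedge\frac Dx\Big). \tag{14}$$

Take $g=1$. The index of $a$ lies in $(-1,0)$, so the sum of (14) over $D$ is $O(a(x))$. Moreover, the values of $D$ outside $[\varepsilon x,x/\varepsilon]$ contribute at most $C\varepsilon^ca(x)$.

In the remaining range, $w_d/w(x)-(d/x)^{-\beta-1}\to0$ uniformly over even $d=m'+j+1$. The rescaled measure $\rho(x)^2U$ converges vaguely, and it is tight there by (13). For fixed $m'$, the sum over $j$ is a Riemann sum over one parity class, which produces the factor $1/2$. This proves (i). The case $x=1$ of (14) also shows that $A$ has finite total mass.

**Proof of (iii).** Set $H(t,j)=\sum_{i\ge\max(t,1)}i\,b_{i+j}$. Apply (9) to $f(i,j)=i$, for which the left-hand side equals $\ell-1$ when $\ell\ge4$. Multiply by $b_\ell$ and sum over $\ell>x$, where $x\ge2$ is an integer. This gives
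$$H(x,1)=\sum_{m,j}A(m,j)\,H(x-m,j),\qquad H(x,1)\asymp\rho(x).$$
For fixed $(m,j)$, the ratio $H(x-m,j)/H(x,1)$ tends to $1$. It is bounded uniformly over $m\le x/2$ and $j\geq1$.

For $m>x/2$, we use $H(x-m,j)\le C\rho(j)$ and (14) with $g=\rho$. Since $a\rho$ is $\mathrm{RV}(-1)$, these terms add up to at most $x^{-1+o(1)}$, which is $o(\rho(x))$. Dividing by $H(x,1)$ and applying dominated convergence gives (iii). ∎

## 5. The size of a Boltzmann block

Let $\ell^*$ be the largest perimeter met in the branching process of Section 2.3, the initial one included.

**Proposition 9.** *Fix $\varepsilon>0$ and $p\in(\delta_-,\delta_+)$. There are $C,c>0$ such that the following hold for all $\ell$, $L$ and $n$.*

(i) $\mathbf P_\ell\big(N\ge L^{\delta_-+\varepsilon},\ \ell^*\le L\big)\le Ce^{-L^c}$.

(ii) $\mathbf P_\ell(N\ge n)\le C\ell^p\,n^{-p/(\delta_-+\varepsilon)}$.

*Moreover, as $\ell\to\infty$:*

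(iii) $\mathbf E_\ell[N]=\ell^{\delta_-+o(1)}$ *and* $\mathbf P_\ell\big(N\ge\ell^{\delta_--\varepsilon}\big)\ge\ell^{-o(1)}$.

The proof relies on a superharmonic function. Write $\mathcal Kf(\ell)=\mathbf E_\ell[\sum_hf(\ell_h)]$ and $\phi_p(\ell)=\ell^p$. For $p<2\beta+1$, the function $\mathcal K\phi_p$ is finite by Lemma 7(ii). The function $e(\ell)=\mathbf E_\ell[N]$ is finite, and $\mathcal Ke=e-1$.

**Lemma 10.** *For every $p\in(\delta_-,\delta_+)$ there is a function $f$ with $\phi_p\le f\le C\phi_p$ such that $X=\sum_hf(\ell_h)-f(\ell)$ satisfies*
$$\mathbf E_\ell[X]\le-c\,\ell^pa(\ell)\qquad\text{and}\qquad\mathbf E_\ell|X|\le C\,\ell^pa(\ell)\qquad\text{for every }\ell .$$

*Proof.* Choose $p'\in(p,\delta_+)$. By Theorem 3, there is $\ell_0$ such that $\phi_p$ and $\phi_{p'}$ both satisfy the first inequality for $\ell>\ell_0$. If $C_1$ is large, then $f_1=\phi_{p'}+C_1e$ satisfies it for every $\ell$.

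Set $f=\min(f_1,C_2\phi_p)$, where $C_2\geq1$ is so large that $f=f_1$ on $[2,\ell_0]$. By monotonicity of $\mathcal K$, the function $f$ also satisfies the first inequality everywhere.

For large $\ell$ we have $f=C_2\phi_p$ on $[\ell/2,\infty)$. Whether or not there is a giant piece, the negative part of $X$ then satisfies
$$X^-\le C\ell^{p-1}\sum_{h\text{ not giant}}i_h .$$
Since $\mathbf E_\ell[X]\le0$, we have $\mathbf E_\ell|X|\le2\,\mathbf E_\ell[X^-]$. Lemma 8 gives the second inequality for large $\ell$. For bounded $\ell$, it follows from $X^-\le f(\ell)$. ∎

*Proof of Proposition 9.* Peel the pieces one at a time, in any fixed order. This takes $N$ steps. The sum $S_t$ of $f$ over the pieces still to be peeled after $t$ steps is a nonnegative supermartingale. The maximal inequality and Lemma 10 give, for every $p\in(\delta_-,\delta_+)$,
$$\mathbf P_\ell(\ell^*>L)\le C(\ell/L)^p,\qquad\qquad\sum_{t\ge0}\mathcal K^t(\phi_pa)\le C\phi_p. \tag{15}$$
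Since $p>1>2-\beta$, we have $\phi_pa\ge c$. In particular, $e\le C\phi_p$.

**(i)** We may assume that $\ell\le L$ and that $L$ is large. Choose $p>\delta_-$ and $\varepsilon'>0$ with $p(1+\varepsilon')<\delta_-+\varepsilon$, and set $n=\lceil L^{\delta_-+\varepsilon}\rceil$.

We first rule out long chains of small pieces. By (7) and Karamata's theorem, if $c_1$ is small enough, then
$$\sum_{i+j\le L}b_{i+j}\,e^{c_1(i+j)/L}\le1-\sum_{k>L}(k-1)b_k+\frac{2c_1}L\sum_{k\le L}k^2b_k\le1 .$$
Consider a step that starts from a perimeter at most $L$. It produces at most $L$ pieces. By (8) and the last display, the probability that all $\ell_h\le L$ while $\sum_h\ell_h>L^{1+\varepsilon'}$ is at most $CL^4e^{-c_1L^{\varepsilon'}}$. A union bound over the first $n$ steps shows that we may discard this event.

On what remains of $\{\ell^*\le L\}$, the first $n$ increments of $S$ are bounded in absolute value by $M=CL^{p(1+\varepsilon')}$. Let $X'=\min(X,M)$ and $\lambda=c_2/M$, where $c_2$ is small. For a step that starts from a perimeter $k\le L$, Lemma 10 gives
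$$\mathbf E_k\big[e^{\lambda X'}\big]\le1+\lambda\,\mathbf E_k[X]+\lambda c_2\,\mathbf E_k|X|\le1+\tfrac\lambda2\,\mathbf E_k[X]\le e^{-c\lambda}.$$
If there are at least $n$ steps, their increments add up to $S_n-S_0\ge-M$. By Markov's inequality, this has probability at most $e^{\lambda M-c\lambda n}\le Ce^{-cn/M}$. This proves (i).

**(ii)** Combine (i) and (15), with $L=n^{1/(\delta_-+\varepsilon)}$.

**(iii)** Let $p\in(1,\delta_-)$. By Theorem 3, $\phi_p\le\mathcal K\phi_p$ outside a finite set, so $\phi_p\le\mathcal K\phi_p+C$ everywhere. Iterating gives
$$\phi_p\le\mathcal K^t\phi_p+Ce\qquad\text{for every }t .$$
We have $\delta_+-\delta_-=2\theta>2-\beta$. Hence $\phi_p\le C\phi_{p'}a$ for $p'$ close enough to $\delta_+$, and (15) shows that $\mathcal K^t\phi_p\to0$. Thus $e\ge c\phi_p$. Together with the upper bound above, this gives $e(\ell)=\ell^{\delta_-+o(1)}$.

Now fix $\varrho\in(1,\delta_+/\delta_-)$. Integrating (ii) gives $\mathbf E_\ell[N^\varrho]\le\ell^{\varrho\delta_-+o(1)}$. By Hölder's inequality,
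$$\mathbf P_\ell\big(N\ge e(\ell)/2\big)\ge\Big(\frac{(e(\ell)/2)^\varrho}{\mathbf E_\ell[N^\varrho]}\Big)^{1/(\varrho-1)}\ge\ell^{-o(1)}.\qquad∎$$

## 6. Applications to random planar maps

### 6.1. Maps with a boundary

**Lemma 11.** *For every $\varepsilon>0$ there are $C,c>0$ such that, for all $k,n\ge1$,*
$$\mathbb P\big(\mathsf L(\mathcal M_k)<k^{\delta_-/\beta-\varepsilon}\big)\le Ce^{-k^c}, \tag{16}$$
$$\mathbb P\big(|V(\mathcal M_k)|\le n,\ \mathsf L(\mathcal M_k)\ge n^{\chi+\varepsilon}\big)\le Ce^{-n^c}\;\mathbb E|V(\mathcal M_k)|. \tag{17}$$

*Proof.* Let $\varepsilon'>0$ be small compared with $\varepsilon$.

For (16), we use the looptree of Section 2.2. List the vertices of the tree in lexicographical order, each with its offspring number and its filled block. This list is an i.i.d. sequence of length $2k+1$, conditioned on an event of probability $F_kr^k/F(r)\ge ck^{-3}$.

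Take $L=k^{1/\beta-\varepsilon'}$. By Propositions 5 and 9(iii), one unconditioned term carries a block with at least $L^{\delta_--\varepsilon'}$ edges with probability at least
$$\sum_{L\le\ell\le2L}\nu(\ell)\,\ell^{-o(1)}=k^{-1+\beta\varepsilon'-o(1)}.$$
The conditional probability that no term does so is at most $Ck^3\exp(-k^{\beta\varepsilon'-o(1)})$. This proves (16).

For (17), take $L=n^{1/(\alpha\beta)+\varepsilon'}$, so that $L^{\delta_-+\varepsilon'}\le n^{\chi+\varepsilon}$. Peel a filled block with law $\mathbf P_\ell$. If a piece with perimeter larger than $L$ appears, then the first such piece is filled according to the Boltzmann law with that perimeter. Lemma 6 and Proposition 9(i) therefore give
$$\sup_\ell\ \mathbf P_\ell\big(V\le n,\ N\ge n^{\chi+\varepsilon}\big)\le Ce^{-n^c}. \tag{18}$$

Iterating Tutte's decomposition gives a root to every block of $\mathcal M_k$. Such a block, together with everything inside its inner faces, is a filled block. The weight of a map with a marked block is the weight of this filled block times a factor that depends only on the rest of the map and on the perimeter.

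Hence the expected number of blocks whose filled block lies in the event of (18) is at most $Ce^{-n^c}$ times the expected number of blocks. A map has fewer blocks than vertices, and (17) follows. ∎

### 6.2. Proof of Theorems 1 and 2

*Proof of Theorem 1.* Consider first $\mathcal M_k$. The lower bound is (16). By (5), we have $|V(\mathcal M_k)|\le k^{\alpha+\varepsilon}$ with probability tending to $1$. The upper bound then follows from (17) with $n=\lceil k^{\alpha+\varepsilon}\rceil$, since $\alpha\chi=\delta_-/\beta$.

We turn to $\mathfrak M_n$. The law $\mathbb P_{\mathsf q}$ is a mixture of the laws of the $\mathcal M_k$, with weights proportional to $q_kF_k$. A map with $n$ edges has at most $n+1$ vertices. So (17) and (5) give
$$\mathbb P_{\mathsf q}\big(n\text{ edges},\ \mathsf L>n^{\chi+\varepsilon}\big)\le Ce^{-n^c}.$$
Dividing by (3) proves the upper bound.

For the lower bound, let $k_n=n^{1/\alpha-\varepsilon'}$, where $\varepsilon'$ is small compared with $\varepsilon$. By the coding of Section 2.1, the maps with $n$ edges whose faces all have half-degree less than $k_n$ have total weight at most
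$$2Z\big(1-\mu([k_n,\infty))\big)^{n+1}\le Ce^{-n^c}.$$
Any other map with $n$ edges can be re-rooted on a face of half-degree $k\ge k_n$, and this operation is at most $2n$-to-one. By (16), those among them with $\mathsf L<k_n^{\delta_-/\beta-\varepsilon'}$ have total weight at most
$$2n\sum_{k\ge k_n}q_kF_k\,Ce^{-k^c}.$$
We have $k_n^{\delta_-/\beta-\varepsilon'}\ge n^{\chi-\varepsilon}$. Dividing by (3) again completes the proof. ∎

*Proof of Theorem 2.* Under $\mathbb P_{\mathsf q}$, the root block has perimeter $\ell$ with probability proportional to $\hat q_\ell B_\ell=y^{-2}w_\ell b_\ell$, which is $\mathrm{RV}(-2\beta-2)$. Given $\ell$, its number of edges has the law of $N$ under $\mathbf P_\ell$. Since $\delta_+<2\beta+1$, we may sum Proposition 9(ii) over $\ell$. Letting $p\uparrow\delta_+$ and $\varepsilon\downarrow0$ gives the upper bound.

For the lower bound, set $m=n^{1/(\chi-\varepsilon)}$, and let $m'\in[m,2m]$ be a possible number of edges. By Theorem 1, $\mathfrak M_{m'}$ has a block with at least $n$ edges with probability at least $1/2$, when $n$ is large. Its law is invariant under uniform re-rooting. So the root edge lies in such a block with probability at least $n/(4m)$.

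Summing over $m'$ and using (3) gives the lower bound $n\,m^{-2-1/\alpha-o(1)}$. As $\varepsilon\to0$, its exponent tends to
$$1-\frac{2+1/\alpha}\chi=1-\frac{2\beta+2}{\delta_-}=-\frac{\delta_+}{\delta_-}.\qquad∎$$

**Remark.** We have identified exponents only. We expect that $\mathsf L(\mathfrak M_n)$, divided by a regularly varying sequence of index $\chi$, converges in distribution, but we do not prove this. The exponent $\chi$ tends to $1$ as $\alpha\uparrow3/2$. The range $\alpha\ge3/2$, where Proposition 5 no longer applies, is not treated here.

## References

[AB19] L. Addario-Berry. A probabilistic approach to block sizes in random maps. *ALEA* 16 (2019).

[BBCK18] J. Bertoin, T. Budd, N. Curien, I. Kortchemski. Martingales in self-similar growth-fragmentations and their connections with random planar maps. *Probab. Theory Related Fields* 172 (2018).

[BBG12] G. Borot, J. Bouttier, E. Guitter. A recursive approach to the $O(n)$ model on random maps via nested loops. *J. Phys. A* 45 (2012).

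[BC22] T. Budd, N. Curien. Simple peeling of planar maps with application to site percolation. *Canad. J. Math.* 74 (2022).

[BDG04] J. Bouttier, P. Di Francesco, E. Guitter. Planar maps as labeled mobiles. *Electron. J. Combin.* 11 (2004).

[BFSS01] C. Banderier, P. Flajolet, G. Schaeffer, M. Soria. Random maps, coalescing saddles, singularity analysis, and Airy phenomena. *Random Structures Algorithms* 19 (2001).

[BGT89] N. H. Bingham, C. M. Goldie, J. L. Teugels. *Regular Variation.* Cambridge University Press, 1989.

[Bro63] W. G. Brown. Enumeration of non-separable planar maps. *Canad. J. Math.* 15 (1963).

[CK14] N. Curien, I. Kortchemski. Random stable looptrees. *Electron. J. Probab.* 19 (2014).

[CMR25] N. Curien, G. Miermont, A. Riera. The scaling limit of planar maps with large faces. arXiv:2501.18566.

[CR20] N. Curien, L. Richier. Duality of random planar maps via percolation. *Ann. Inst. Fourier* 70 (2020).

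[Cur23] N. Curien. *Peeling Random Planar Maps.* Lecture Notes in Mathematics 2335, Springer, 2023.

[DS11] B. Duplantier, S. Sheffield. Liouville quantum gravity and KPZ. *Invent. Math.* 185 (2011).

[GW99] Z. Gao, N. C. Wormald. The size of the largest components in random planar maps. *SIAM J. Discrete Math.* 12 (1999).

[IL71] I. A. Ibragimov, Yu. V. Linnik. *Independent and Stationary Sequences of Random Variables.* Wolters-Noordhoff, 1971.

[JS15] S. Janson, S. Ö. Stefánsson. Scaling limits of random planar maps with a unique large face. *Ann. Probab.* 43 (2015).

[KR20] I. Kortchemski, L. Richier. The boundary of random planar maps via looptrees. arXiv:1802.00647.

[MM07] J.-F. Marckert, G. Miermont. Invariance principles for random bipartite planar maps. *Ann. Probab.* 35 (2007).

[NQSZ23] P. Nolin, W. Qian, X. Sun, Z. Zhuang. Backbone exponent for two-dimensional percolation. arXiv:2309.05050.

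[Ric18] L. Richier. Limits of the boundary of random planar maps. *Probab. Theory Related Fields* 172 (2018).

[Tut63] W. T. Tutte. A census of planar maps. *Canad. J. Math.* 15 (1963).
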